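\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bc}{\boldsymbol{\chi}}
\newcommand{\lf}{\left\lfloor}
\newcommand{\rf}{\right\rfloor}

\begin{document}

\title{Normality of the powers of Champernowne-type numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the square of Champernowne's number, and every other non-constant rational polynomial in it, is normal in base $10$. The same holds in any base $q$ for the concatenation of the values of a polynomial with rational coefficients. From degree two on we obtain a power saving in the discrepancy, which Champernowne's number itself does not have. All these numbers remain normal along the squares and other polynomial sequences of positions.
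\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $q\geq2$. The digits in base $q$ of the fractional part $\{\theta\}$ of a real number $\theta$ are
\[
z_m(\theta)=\lf q\{q^{m-1}\theta\}\rf\qquad(m\geq1).
\]
The number $\theta$ is normal in base $q$ if, for every $\ell$, each block of $\ell$ digits appears in this sequence with frequency $q^{-\ell}$. Equivalently, the discrepancy
\[
\mathcal{D}_N(\theta)=\sup_{0\leq x<y\leq1}
\left|\frac{\#\{0\leq n<N\colon x\leq\{q^n\theta\}<y\}}{N}-(y-x)\right|
\]
tends to zero (see \cite[Chapter 1]{KN}). A number with this property in every base is absolutely normal.

Almost all numbers are normal by a theorem of Borel \cite{Borel}. The standard example, in base $10$, is Champernowne's number \cite{Champernowne}
\[
C_{10}=0.1\,2\,3\,4\,5\,6\,7\,8\,9\,10\,11\,12\,13\dots.
\]
It belongs to the family
\[
\sigma_q(f)=0.\lf f(1)\rf_q\lf f(2)\rf_q\lf f(3)\rf_q\dots,
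\]
in which $\lf x\rf_q$ is the word representing $\lf x\rf$ in base $q$. After work of Besicovitch \cite{Besicovitch} on the squares, Davenport and Erd\H{o}s \cite{DE} proved normality for polynomials $f$ with positive integer values. Schiffer \cite{Schiffer} allowed rational coefficients, and Nakai and Shiokawa \cite{NS} real ones. Schiffer also showed that $\mathcal{D}_N(C_{10})\ll1/\log N$ and that this order is attained for infinitely many $N$; see also Becher and Graus \cite{BG}. We shall assume throughout that
\begin{equation}\label{eq:f}
f\in\Q[x],\qquad d=\deg f\geq1,\qquad f(n)\geq1\quad(n=1,2,\dots).
\end{equation}

Much less is known once arithmetic is performed on such a number. Wall \cite{Wall} proved that $x\mapsto ax+b$ preserves normality when $a\neq0$ and $b$ are rational. For products no such principle is available (see Bergelson and Downarowicz \cite{BD}), and Manai \cite{ManaiOp} showed that no non-affine $C^2$ map preserves normality in a given base. So the normality of $C_{10}$ does not by itself say anything about $C_{10}^2$.

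The known positive results for non-linear maps concern either random numbers, as in \cite{ManaiMix}, or numbers built for the purpose. Becher and Madritsch \cite{BM} gave an algorithm producing a normal number with a normal reciprocal. Manai \cite{ManaiTr} constructed a computable $x$ such that $P(x)$ is absolutely normal for all non-constant $P\in\Z[x]$. He points out that no concrete $x$ with both $x$ and $x^2$ normal had been known before. His algorithm needs at least exponential time, and he asks for an efficient one. To our knowledge it has remained open whether the square of any of the numbers $\sigma_q(f)$ is normal.

We show that for a single base no special construction is required, because the classical examples already have this property.

\begin{thm}\label{thm:main}
Let $f$ satisfy \eqref{eq:f} and let $P\in\Q[x]$ have degree $s\geq2$. There is an $\eta>0$, depending only on $d$ and $s$, such that
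\[
\mathcal{D}_N\bigl(P(\sigma_q(f))\bigr)\ll N^{-\eta}.
\]
\end{thm}

By Schiffer's lower bound this estimate is false for $s=1$. In that sense the digits of $C_{10}^2$ are far better distributed than those of $C_{10}$. Linear polynomials in $\sigma_q(f)$ are still normal by \cite{NS} and \cite{Wall}, and so Weyl's criterion gives the following.

\begin{cor}\label{cor:all}
Let $f$ satisfy \eqref{eq:f} and put $\theta=\sigma_q(f)$. Then $P(\theta)$ is normal in base $q$ for every non-constant $P\in\Q[x]$. For every $s$, the sequence $(q^n\theta,q^n\theta^2,\dots,q^n\theta^s)_{n\geq0}$ is uniformly distributed modulo $1$.
\end{cor}

Our second theorem concerns digits at sparse positions. Normality gives no information about these, since it is unaffected by changes on a set of density zero. A well-known result of this kind, due to Drmota, Mauduit and Rivat \cite{DMR}, is that the Thue--Morse sequence is normal along the squares. Part (a) below includes the corresponding statement for Champernowne's number.

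\begin{thm}\label{thm:sparse}
Let $f$ satisfy \eqref{eq:f}, let $P\in\Q[x]$ have degree $s\geq1$, and write $z_m=z_m(P(\sigma_q(f)))$. Let $g\in\Z[x]$ have degree $r\geq1$ and be positive at the positive integers.
\begin{enumerate}[(a)]
\item If $r\geq2$, then $0.z_{g(1)}z_{g(2)}z_{g(3)}\dots$ is normal in base $q$.
\item If $s\geq2$, then the number of primes $p\leq X$ for which the word $z_{g(p)}z_{g(p)+1}\cdots z_{g(p)+\ell-1}$ equals a given block of length $\ell$ is
\[
q^{-\ell}\pi(X)+\mathcal{O}(X^{1-\eta}),
\]
where $\pi$ counts the primes and $\eta>0$ depends only on $d$, $s$ and $r$.
\end{enumerate}
\end{thm}

\begin{rem}
Since $0$ is not normal, Corollary \ref{cor:all} contains the transcendence of $\sigma_q(f)$, which for integer-valued $f$ is a theorem of Mahler \cite{Mahler}. We prove nothing about bases multiplicatively independent of $q$. Thus we settle the one-base form of Manai's question, but not the form concerning absolute normality.
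\end{rem}

Both theorems follow from one statement on exponential sums, Theorem \ref{thm:central}, as we explain in Section \ref{sec:prelim}. The main step is taken in Section~\ref{sec:partI}. There we divide the digit positions $m$ into ranges on which $q^mP(\sigma_q(f))$ is, modulo $1$ and along progressions of small modulus, very close to a polynomial in $m$. We also determine enough about the top coefficient of this polynomial to estimate the resulting sums in Section \ref{sec:sums}. Section \ref{sec:partII} adds up the contributions of the ranges.

\section{Preliminaries}\label{sec:prelim}

We write $e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to the nearest integer. The letter $p$ is reserved for primes. Unless we say otherwise, implied constants and the meaning of ``large'' may depend on $q$, $f$, $P$, $g$ and any other fixed parameter.

Let $\alpha>0$ be the leading coefficient of $f$, let $w$ be a positive integer with $wf\in\Z[x]$, and put $F(a)=\lf f(a)\rf$. Since $f(a+w)-f(a)\in\Z$ for $a\in\Z$, the function $F-f$ has period $w$ on the integers.

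We first sort the words $\lf f(a)\rf_q$ by their length. Let $a_k$ be the least positive integer with $f(a_k)\geq q^k$, so that $a_k\sim(q^k/\alpha)^{1/d}$. For large $k$ the integer $F(a)$ has exactly $k$ digits if and only if $a_{k-1}\leq a<a_k$. Together these words occupy
\[
\nu_k=k(a_k-a_{k-1})\sim\alpha^{-1/d}(1-q^{-1/d})\,kq^{k/d}
\]
positions. Put $\lambda=2^{1/(2d)}$. We fix $k_0\geq1$ such that for all $k>k_0$ this description is valid, $\nu_k>0$ and $\nu_{k+1}\geq\lambda\nu_k$. Deleting the first words of $\sigma_q(f)$ leaves
\[
\sigma=0.\lf f(a_{k_0})\rf_q\lf f(a_{k_0}+1)\rf_q\lf f(a_{k_0}+2)\rf_q\dots.
\]
In $\sigma$ the words of length $k$ end at position $m_k=\sum_{k_0<i\leq k}\nu_i$. We have $m_{k_0}=0$ and, for $k>k_0$,
\begin{equation}\label{eq:mk}
m_k\asymp kq^{k/d},\qquad m_{k+1}\geq\lambda m_k,\qquad m_k-m_{k-1}=\nu_k\equiv0\pmod k.
\end{equation}

The two theorems of the introduction rest on the following estimates.

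\begin{thm}\label{thm:central}
Let $P\in\Q[x]$ have degree $s\geq1$ and put $\xi=P(\sigma)$. Let $g\in\Z[x]$ have degree $r\geq1$ and leading coefficient $\gamma>0$.
\begin{enumerate}[(i)]
\item If $s\geq2$, then there is an $\eta=\eta(d,s,r)>0$ such that
\[
\sum_{n\leq X}e\bigl(hq^{g(n)}\xi\bigr)\ll X^{1-\eta}
\quad\text{and}\quad
\sum_{p\leq X}e\bigl(hq^{g(p)}\xi\bigr)\ll X^{1-\eta},
\]
uniformly for integers $1\leq h\leq X^{1/4}$.
\item If $r\geq2$, then for every fixed non-zero $(h_1,\dots,h_\ell)\in\Z^\ell$,
\[
\sum_{n\leq X}e\Bigl(\sum_{i=1}^\ell h_iq^{g(n+i)}\xi\Bigr)=o(X).
\]
\end{enumerate}
\end{thm}

The number $\sigma_q(f)$ is a rational polynomial of degree one in $\sigma$. Hence Theorem \ref{thm:central} applies equally to $\xi=P(\sigma_q(f))$. We combine it with the Erd\H{o}s--Tur\'an inequality \cite[Chapter 2, Theorem 2.5]{KN}: for real $x_1,\dots,x_Y$, an integer $H\geq1$ and $0\leq x<y\leq1$,
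\begin{equation}\label{eq:ET}
\#\{n\colon x\leq\{x_n\}<y\}-(y-x)Y
\ll\frac YH+\sum_{h=1}^H\frac1h\Bigl|\sum_{n=1}^Ye(hx_n)\Bigr|,
\end{equation}
with an absolute implied constant.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use part (i) with $g(x)=x-1$ and $X=N$, and take $H=\lf N^{1/4}\rf$ in \eqref{eq:ET}. The discrepancy is then $\ll N^{-1/4}+N^{-\eta}\log N$, and it remains to decrease $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
We apply Theorem \ref{thm:central} to $g-1$. By (ii) and Weyl's criterion the vectors $(q^{g(n+i)-1}\xi)_{1\leq i\leq\ell}$ are uniformly distributed modulo $1$. Prescribing $z_{g(n+1)},\dots,z_{g(n+\ell)}$ amounts to placing this vector in a cube of volume $q^{-\ell}$, which gives (a). Likewise, a given block of length $\ell$ starts at position $g(p)$ exactly when $\{q^{g(p)-1}\xi\}$ lies in a certain interval of length $q^{-\ell}$. So (b) follows from (i) and \eqref{eq:ET} with $H=\lf X^{1/4}\rf$.
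\end{proof}

The rest of the paper is devoted to Theorem \ref{thm:central}. The numbers $q^{g(n)}\xi$ do not change when $(P,g)$ is replaced by $(qP,g-1)$. After doing this finitely often we may assume that
\begin{equation}\label{eq:P}
vP(x)=\sum_{t=0}^sy_tx^t\in\Z[x],\qquad y_s\neq0,
\end{equation}
for a positive integer $v$ coprime to $q$. Finally we put
\[
D=s(d+1)-1.
\]

\section{Proof of Theorem \ref{thm:central}, Part I}\label{sec:partI}

In this section we replace the exponential phase $q^m\xi$ by polynomial phases.

\begin{prop}\label{prop:structure}
Let $0<\vartheta\leq1/4$. There are $C=C(d,s)$ and $\delta=\delta(d,s,\vartheta)>0$ with the following property. For every large integer $N$ one can remove from $\{1,\dots,N\}$ a union of $\mathcal{O}((\log N)^s)$ intervals of length at most $2N^{1-\delta}$, such that to each maximal interval $I$ of remaining integers there belong integers $\kappa$, $L$, $M$, $A$, $j$ with
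\begin{equation}\label{eq:sizes}
\begin{gathered}
N^{d-\vartheta}\leq q^\kappa\leq N^d,\qquad\kappa\mid L,\qquad1\leq L\ll(\log N)^C,\\
1\leq M\leq N^\vartheta,\qquad1\leq|A|\leq N^\vartheta,
\end{gathered}
\end{equation}
and real polynomials $\varphi_u$ $(u\in\Z)$ of degree at most $D$ with
\begin{equation}\label{eq:approx}
\|q^m\xi-\varphi_u(m)\|\leq2^{-\sqrt N}\qquad(m\in I,\ m\equiv u\bmod L).
\end{equation}
The coefficient $\beta_u$ of $x^D$ in $\varphi_u$ satisfies
\begin{equation}\label{eq:top}
M\beta_u\equiv\frac{Aq^{\langle u-j\rangle}}{q^\kappa-1}\pmod1,
\end{equation}
where $\langle\cdot\rangle$ is the least non-negative residue modulo $\kappa$.
\end{prop}

Three ingredients of the proof are classical. The expansion of $\sigma$ as a lacunary series with rational coefficients is Mahler's \cite{Mahler}. Cutting a power of a lacunary series inside a gap of a sumset is the method of Knight \cite{Knight}, developed further in \cite{BBCP}. The use of the binomial theorem to turn $q^m$ into a polynomial is familiar from Korobov's work on periodic fractions \cite{Korobov}. What has to be added is control of the denominator of the truncated series. We shall see that only boundedly many word lengths contribute to it, and that the contribution of one of them cannot cancel.

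For $k,a\geq1$ let
\[
T_k(a)=\sum_{i\geq0}F(a+i)q^{-k(i+1)}.
\]
The words of length $k$ contribute to $\sigma$ the amount
\begin{equation}\label{eq:Bk}
\begin{split}
B_k&=q^{-m_{k-1}}\sum_{0\leq i<a_k-a_{k-1}}F(a_{k-1}+i)q^{-k(i+1)}\\
&=q^{-m_{k-1}}T_k(a_{k-1})-q^{-m_k}T_k(a_k).
\end{split}
\end{equation}
Thus $\sigma=\sum_{k>k_0}B_k$ and $q^{m_k}B_k\in\Z$. For $a\leq a_k$ we have $F(a+i)\ll q^k(1+i)^d$, and hence $T_k(a)\ll1$.

Let $\cS_t$ be the set of sums of $t$ not necessarily distinct numbers $m_k$ with $k\geq k_0$. Since $m_{k_0}=0$, we have $\{0\}=\cS_0\subset\cS_1\subset\cS_2\subset\cdots$. For real $x$ put
\[
\cK_t(x)=\{k>k_0\colon m_{k-1}\leq x-b<m_k\text{ for some }b\in\cS_t\}.
\]

\begin{lem}\label{lem:few}
The cardinality of $\cK_t(x)$ is bounded in terms of $d$ and $t$ alone.
\end{lem}

\begin{proof}
If $t=0$ or $x\leq0$, the set has at most one element. Let $t\geq1$ and $x>0$. By \eqref{eq:mk}, at most $c=1+\log(2t)/\log\lambda$ of the numbers $m_k$ lie in $(x/(2t),x]$. Take $k\in\cK_t(x)$ with a corresponding $b$, and let $m_{k'}$ be the largest of the $t$ summands of $b$.

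If $m_{k'}\leq x/(2t)$, then $b\leq x/2$, so that $m_k>x/2$ and $m_{k-1}\leq x$. This leaves at most $c+1$ values of $k$. Otherwise $x/(2t)<m_{k'}\leq x$, which leaves at most $c$ values of $k'$, and $k\in\cK_{t-1}(x-m_{k'})$. The lemma follows by induction on $t$.
\end{proof}

\begin{lem}\label{lem:cong}
Let $L$ be a positive multiple of $wk$, and put $U=q^L-1$ and $c_k=d!\,\alpha(L/k)^d$. Then $c_k$ is a positive integer, and for all $a\geq1$
\[
U^dT_k(a)\equiv\frac{c_k}{q^k-1}\pmod1.
\]
Moreover $U^{d+1}T_k(a)$ is an integer congruent to $c_kL/k$ modulo $q^k-1$.
\end{lem}

\begin{proof}
We have $c_k\in\Z$ because $w\alpha\in\Z$ and $w\mid L/k$. For an integer sequence $G$ of polynomial growth write $T[G]=\sum_{i\geq0}G(a+i)q^{-k(i+1)}$. Then $q^kT[G]=G(a)+T[G(\cdot+1)]$. Applying this $L/k$ times gives
\[
UT[G]\equiv T[\Delta G]\pmod1,\qquad\Delta G(x)=G(x+L/k)-G(x).
\]
Hence $U^dT_k(a)\equiv T[\Delta^dF]\pmod1$. As $F-f$ has period $w$, we have $\Delta^dF=\Delta^df=c_k$, and the first congruence follows. For the second one we multiply by $U$ and note that $U\equiv0$ and $U/(q^k-1)\equiv L/k$ modulo $q^k-1$.
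\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
Let $C\geq1$ be the bound of Lemma \ref{lem:few} for $t=s-1$, and put $\delta=\vartheta/(2dC^2)\leq1/8$. We remove all $m$ with $|m-b|\leq N^{1-\delta}$ for some $b\in\cS_s$. Only elements $b\leq2N$ matter, and there are $\mathcal{O}((\log N)^s)$ of them. Let $I$ be a maximal interval of remaining integers and let $\mu$ be its least element.

\medskip\noindent\textbf{Step 1. Truncation.}
For $0\leq t\leq s$, a tuple $\bk=(k_1,\dots,k_t)$ of integers greater than $k_0$, and $\bc\in\{0,1\}^t$, put $|\bc|=\sum_i\chi_i$ and
\[
m(\bk,\bc)=\sum_{i=1}^tm_{k_i-1+\chi_i},\qquad
T(\bk,\bc)=\prod_{i=1}^tT_{k_i}(a_{k_i-1+\chi_i}).
\]
Multiplying out \eqref{eq:Bk} we obtain the absolutely convergent series
\[
\sigma^t=\sum_{\bk}\sum_{\bc}(-1)^{|\bc|}q^{-m(\bk,\bc)}T(\bk,\bc).
\]
We keep the terms with $\bc\in E(\bk)=\{\bc\colon m(\bk,\bc)\leq\mu\}$. With the coefficients $y_t$ of \eqref{eq:P} we set
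\[
Z(\bk)=\sum_{\bc\in E(\bk)}(-1)^{|\bc|}q^{\mu-m(\bk,\bc)}T(\bk,\bc),\qquad
\rho=\sum_{t=0}^sy_t\sum_{\bk=(k_1,\dots,k_t)}Z(\bk).
\]
Only finitely many of the sets $E(\bk)$ are non-empty.

Let $m\in I$. The exponent $b=m(\bk,\bc)$ of an omitted term belongs to $\cS_s$ and exceeds $\mu$. By the choice of $I$ it therefore exceeds $m+N^{1-\delta}$. Each value $b$ arises from $\mathcal{O}((\log b)^s)$ terms, and $T(\bk,\bc)\ll1$. The omitted terms thus contribute $\mathcal{O}(q^{-N^{1-\delta}}(\log N)^s)$ to $q^m\xi$, and for large $N$
\begin{equation}\label{eq:trunc}
\bigl|q^m\xi-q^{m-\mu}\rho/v\bigr|\leq2^{-\sqrt N}\qquad(m\in I).
\end{equation}

\medskip\noindent\textbf{Step 2. The word lengths that enter the denominator.}
Put $\cK=\cK_{s-1}(\mu)$, so that $\#\cK\leq C$. If $k\in\cK$, then $m_{k-1}\leq\mu-b<m_k$ for some $b\in\cS_s$. Hence $m_{k-1}\leq N$ and $m_k>N^{1-\delta}$. By \eqref{eq:mk} we get $k\asymp\log N$ and, for large $N$,
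\begin{equation}\label{eq:active}
N^{d-2d\delta}\leq q^k\leq N^d\qquad(k\in\cK).
\end{equation}

Given $\bk$, let $R$ be the set of indices $i$ with $k_i\in\cK$. We claim that $Z(\bk)$ is a linear combination, with integer coefficients, of the products
\begin{equation}\label{eq:products}
\prod_{i\in R}T_{k_i}(a_{k_i-1+\chi_i})\qquad(\chi_i\in\{0,1\}).
\end{equation}
Suppose that changing the coordinate $\chi_i$ alone alters membership of $E(\bk)$. Then $b+m_{k_i-1}\leq\mu<b+m_{k_i}$, where $b\in\cS_{s-1}$ is the sum of the other terms of $m(\bk,\bc)$, and so $i\in R$. Membership of $E(\bk)$ therefore depends only on $(\chi_i)_{i\in R}$. Fix an admissible choice of these coordinates and sum over the others. By \eqref{eq:Bk} the product \eqref{eq:products} receives the coefficient
\[
\pm\,q^{\mu-\sum_{i\in R}m_{k_i-1+\chi_i}}\prod_{i\notin R}B_{k_i}.
\]
Taking $\chi_i=1$ for all $i\notin R$ gives an element of $E(\bk)$, so the exponent of $q$ here is at least $\sum_{i\notin R}m_{k_i}$. Since $q^{m_k}B_k\in\Z$, the claim follows.

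Let $L_0$ be the product of $w$, the multiplicative order of $q$ modulo $v$, and all $k\in\cK$. Put
\[
L=vL_0\ll(\log N)^C,\qquad U=q^L-1.
\]
As $D+1=s(d+1)$, the claim and Lemma \ref{lem:cong}, used with $L_0$, show that $(q^{L_0}-1)^{D+1}\rho\in\Z$. Furthermore $U/(q^{L_0}-1)=\sum_{0\leq i<v}q^{iL_0}$ is divisible by $v$. Consequently
\begin{equation}\label{eq:kill}
U^{D+1}\rho/v\in\Z.
\end{equation}

\medskip\noindent\textbf{Step 3. The term that does not cancel.}
Let
\[
W=\prod_{\substack{k,k'\in\cK\\k<k'}}(q^{k'-k}-1).
\]
By \eqref{eq:active} we have $1\leq W\leq N^{d\delta C^2}=N^{\vartheta/2}$. We compute $WU^D\rho$ modulo $1$, treating three kinds of tuples separately. From now on $c_k$ is formed with $L$.

\smallskip\noindent\textbf{Case 1.} \textit{Fewer than $s$ entries of $\bk$ lie in $\cK$.} This includes all tuples with $t<s$. Since $(s-1)(d+1)\leq D$, the claim of Step 2 and Lemma~\ref{lem:cong} give $U^DZ(\bk)\in\Z$.

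\smallskip\noindent\textbf{Case 2.} \textit{There are $s$ entries, all in $\cK$, and two of them, $k<k'$, differ.} In $U^DT(\bk,\bc)$ we attach $U^d$ to one factor with index $k$ and $U^{d+1}$ to each of the other $s-1$ factors. By Lemma \ref{lem:cong} the denominator of $U^DT(\bk,\bc)$ divides $q^k-1$. In the same way it divides $q^{k'}-1$. It then divides $q^{k'-k}-1$, and so $WU^DZ(\bk)\in\Z$.

\smallskip\noindent\textbf{Case 3.} \textit{There are $s$ entries, all equal to one $k\in\cK$.} Distributing the powers of $U$ as in Case 2 we find, for every $\bc$,
\[
U^DT(\bk,\bc)\equiv\frac{c_k^s(L/k)^{s-1}}{q^k-1}\pmod1.
\]
Here $m(\bk,\bc)=sm_{k-1}+|\bc|\nu_k$. If $\mu<sm_{k-1}$, then $Z(\bk)=0$. Otherwise let $i^*$ be the largest integer in $[0,s]$ with $sm_{k-1}+i^*\nu_k\leq\mu$, so that $E(\bk)=\{\bc\colon|\bc|\leq i^*\}$. Since $k\mid\nu_k$, we have $q^{\nu_k}\equiv1$ modulo $q^k-1$. Together with $\sum_{i\leq i^*}(-1)^i\binom si=(-1)^{i^*}\binom{s-1}{i^*}$ this gives
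\[
U^DZ(\bk)\equiv(-1)^{i^*}\binom{s-1}{i^*}
\frac{c_k^s(L/k)^{s-1}q^{\mu-sm_{k-1}}}{q^k-1}\pmod1.
\]
The binomial coefficient vanishes exactly when $i^*=s$, that is, when $\mu\geq sm_k$.

\smallskip
There is exactly one $\kappa>k_0$ with $sm_{\kappa-1}\leq\mu<sm_\kappa$. Define $i^*\leq s-1$ as above for $k=\kappa$. Then
\[
b=i^*m_\kappa+(s-1-i^*)m_{\kappa-1}\in\cS_{s-1}
\]
satisfies $m_{\kappa-1}\leq\mu-b<m_\kappa$, so $\kappa$ does belong to $\cK$. Adding up the three cases we arrive at
\begin{equation}\label{eq:survive}
WU^D\rho\equiv\frac{Aq^{\mu-j}}{q^\kappa-1}\pmod1,
\end{equation}
where $j=sm_{\kappa-1}\leq\mu$ and
\[
A=(-1)^{i^*}\binom{s-1}{i^*}y_sWc_\kappa^s(L/\kappa)^{s-1}
\]
is a non-zero integer.

\medskip\noindent\textbf{Step 4. The polynomials.}
Given $u$, choose $u'\equiv u\pmod L$ with $\mu\leq u'<\mu+L$. Every $m\in I$ in this residue class has the form $u'+Lx$ with an integer $x\geq0$. By \eqref{eq:kill},
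\[
\frac{q^{m-\mu}\rho}v=\frac{q^{u'-\mu}\rho}v(1+U)^x
\equiv\frac{q^{u'-\mu}\rho}v\sum_{i=0}^D\binom{(m-u')/L}{i}U^i\pmod1.
\]
We take the right-hand side as $\varphi_u(m)$. Then \eqref{eq:approx} follows from \eqref{eq:trunc}, and
\[
\beta_u=\frac{q^{u'-\mu}U^D\rho}{v\,D!\,L^D}.
\]
With $M=v\,D!\,L^DW$, the congruence \eqref{eq:top} follows from \eqref{eq:survive} and $\kappa\mid L$. Both $M$ and $|A|$ are $\ll L^DN^{\vartheta/2}$, and $2d\delta\leq\vartheta$ in \eqref{eq:active}. Hence \eqref{eq:sizes} holds for large $N$.
\end{proof}

\section{Exponential sum estimates}\label{sec:sums}

We now estimate the sums of Theorem \ref{thm:central} over one range of positions. Throughout this section $X$ is large and $N\asymp X^r$. We denote by $I$ one of the intervals of Proposition \ref{prop:structure}, and by $\kappa,L,M,A,j$ its parameters.

The denominator $q^\kappa-1$ in \eqref{eq:top} is roughly $N^d$. If $s\geq2$, then $D\geq2d+1$, so this is far below $N^D$ and there is cancellation in every residue class modulo $L$. This is the source of the power saving. If $s=1$, then $D=d$, and the positions close to either end of a word have to be set aside.

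\subsection{Polynomial phases}
Both situations are covered by one criterion.

\begin{prop}\label{prop:minor}
Let $K\geq2$ and $0<\tau\leq1/2$. Let $\psi$ be a real polynomial of degree at most $K$ whose coefficient $\beta$ of $x^K$ satisfies
\begin{equation}\label{eq:minor}
\|b\beta\|\geq X^{\tau-K}\qquad\text{for all integers }1\leq b\leq X^\tau.
\end{equation}
Then for every arithmetic progression $Q$ of integers contained in $[1,X]$,
\[
\Bigl|\sum_{n\in Q}e(\psi(n))\Bigr|+\Bigl|\sum_{p\in Q}e(\psi(p))\Bigr|\ll X^{1-\tau4^{-K}},
\]
where the implied constant depends only on $K$ and $\tau$.
\end{prop}

We combine Dirichlet's approximation theorem with the following two bounds. In the study of normal numbers this argument goes back to Davenport and Erd\H{o}s \cite{DE}. For primes it is used, with Harman's bound, by Madritsch \cite[Section 4.3]{Madritsch}.

\begin{lem}[{\cite[Lemma 2.4]{Vaughan}, \cite[Theorem 1]{Harman}}]\label{lem:WH}
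Let $\psi$ be a real polynomial of degree $K\geq2$ with leading coefficient $\beta$, and let $a$ and $b\geq1$ be coprime integers with $|b\beta-a|<1/b$. For $Y\geq1$ and $\varepsilon>0$,
\begin{align*}
\sum_{n\leq Y}e(\psi(n))&\ll Y^{1+\varepsilon}\Bigl(\frac1b+\frac1Y+\frac b{Y^K}\Bigr)^{2^{1-K}},\\
\sum_{p\leq Y}(\log p)\,e(\psi(p))&\ll Y^{1+\varepsilon}\Bigl(\frac1b+\frac1{Y^{1/2}}+\frac b{Y^K}\Bigr)^{4^{1-K}},
\end{align*}
with implied constants depending only on $K$ and $\varepsilon$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
The congruence defining $Q$ can be detected by an average of additive characters. This adds a linear polynomial to $\psi$ and does not change $\beta$. A sum over an interval is a difference of two initial sums, so it is enough to treat $n\leq Y$ and $p\leq Y$ for $Y\leq X$.

By Dirichlet's theorem there are coprime $a,b$ with $1\leq b\leq X^{K-\tau}$ and $|b\beta-a|<X^{\tau-K}\leq1/b$. Condition \eqref{eq:minor} forces $\beta\neq0$ and $b>X^\tau$. Since $K2^{1-K}\leq1$, both bounds of Lemma \ref{lem:WH} increase with $Y$. They are therefore $\ll X^{1+\varepsilon-\tau4^{1-K}}$ for all $Y\leq X$. We choose $\varepsilon=\tau4^{-K}$ and remove the weight $\log p$ by partial summation.
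\end{proof}

\subsection{A single position}
The next estimate will give part (i) of Theorem \ref{thm:central}.

\begin{prop}\label{prop:single}
Let $s\geq2$ and $\vartheta=1/8$. Let $J\subset[1,X]$ be an interval of integers with $g(J)\subset I$. Then for $1\leq h\leq X^{1/4}$,
\[
\Bigl|\sum_{n\in J}e\bigl(hq^{g(n)}\xi\bigr)\Bigr|+\Bigl|\sum_{p\in J}e\bigl(hq^{g(p)}\xi\bigr)\Bigr|\ll LX^{1-4^{-rD-1}}.
\]
\end{prop}

\begin{proof}
We split $J$ into residue classes modulo $L$. If $n\equiv u\pmod L$, then $g(n)\equiv g(u)\pmod L$. By \eqref{eq:approx} we may replace the phase on this class by
\[
\psi(n)=h\varphi_{g(u)}(g(n)),
\]
at a total cost of $\mathcal{O}(hX2^{-\sqrt N})=\mathcal{O}(1)$. The degree of $\psi$ is at most $K=rD$, and its coefficient of $x^K$ is $\beta=h\gamma^D\beta_{g(u)}$.

Let $1\leq b\leq X^{1/4}$. By \eqref{eq:sizes} the non-zero integer $bh\gamma^DA$ is $\mathcal{O}(N^{5/8})$, while $q^\kappa\geq N^{7/8}$. So it is not divisible by $q^\kappa-1$, and neither is its product with a power of $q$. Now \eqref{eq:top} gives $\|Mb\beta\|\geq q^{-\kappa}$, whence
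\[
\|b\beta\|\geq M^{-1}q^{-\kappa}\geq N^{-d-1/8}\gg X^{-r(d+1/8)}.
\]
Since $K\geq r(2d+1)$, condition \eqref{eq:minor} holds with $\tau=1/4$ for large $X$. We apply Proposition \ref{prop:minor} to each of the $L$ classes.
\end{proof}

\subsection{Several positions}
For part (ii) we must also prevent the top coefficients belonging to different positions from cancelling one another.

\begin{prop}\label{prop:several}
Let $s\geq1$ and $r\geq2$. Fix a non-zero $(h_1,\dots,h_\ell)\in\Z^\ell$ and $0<\varepsilon<1/4$, and let $\vartheta=\varepsilon/8$. Let $J\subset[1,X]$ be an interval of integers with $g(n+i)\in I$ for all $n\in J$ and $1\leq i\leq\ell$. Then
\[
\Bigl|\sum_{n\in J}e\Bigl(\sum_{i=1}^\ell h_iq^{g(n+i)}\xi\Bigr)\Bigr|
\leq3\ell^2\varepsilon\,\#J+\mathcal{O}\bigl(LX^{1-\vartheta4^{-rD}}\bigr).
\]
\end{prop}

The residue classes that we discard are counted by the following lemma.

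\begin{lem}\label{lem:residues}
Let $G\in\Z[x]$ be non-constant and $0<\varepsilon<1/4$. If $\kappa$ is large in terms of $G$ and $\varepsilon$, then for every real $x$ at most $3\varepsilon\kappa$ residues $n$ modulo $\kappa$ satisfy $\|G(n)/\kappa-x\|<\varepsilon$.
\end{lem}

\begin{proof}
For each fixed $h\geq1$ we have $\sum_{n\leq\kappa}e(hG(n)/\kappa)=o(\kappa)$. Indeed, if $G$ is linear, the sum vanishes for large $\kappa$. Otherwise the leading coefficient of $hG/\kappa$ is a fraction with reduced denominator $b\asymp\kappa$, and the first bound of Lemma \ref{lem:WH} applies. By \eqref{eq:ET} the discrepancy of the points $G(n)/\kappa$, $1\leq n\leq\kappa$, tends to zero. The number in question is therefore $(2\varepsilon+o(1))\kappa$, uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:several}]
Call $n$ regular if
\[
\Bigl\|\frac{g(n+i)-j}\kappa\Bigr\|\geq\varepsilon\qquad(1\leq i\leq\ell)
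\]
and
\[
\Bigl\|\frac{g(n+i)-g(n+i')}\kappa\Bigr\|\geq\varepsilon\qquad(1\leq i<i'\leq\ell).
\]
These are at most $\ell^2$ conditions, and they depend only on $n$ modulo $\kappa$. Since $r\geq2$, the polynomials $g(x+i)-g(x+i')$ are non-constant. Also $\kappa\asymp\log X$ is large. By Lemma \ref{lem:residues}, at most $3\ell^2\varepsilon\,\#J+\kappa$ elements of $J$ fail to be regular, and we estimate their terms trivially.

As $\kappa\mid L$, the regular integers form a union of residue classes $u$ modulo $L$. On such a class \eqref{eq:approx} allows us, at a total cost of $\mathcal{O}(1)$, to use the phase
\[
\psi(n)=\sum_{i=1}^\ell h_i\varphi_{g(u+i)}(g(n+i)).
\]
Its degree is at most $K=rD\geq2$. By \eqref{eq:top} its coefficient $\beta$ of $x^K$ satisfies $M\beta\equiv\omega\pmod1$, where
\[
\omega=\frac{\gamma^DA}{q^\kappa-1}\sum_{i=1}^\ell h_iq^{t_i},\qquad t_i=\langle g(u+i)-j\rangle.
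\]
By regularity the $t_i$ lie in $[\varepsilon\kappa,(1-\varepsilon)\kappa]$ and differ from one another by at least $\varepsilon\kappa$. The last sum is thus dominated by the non-zero term with the largest $t_i$, and
\[
q^{-(1-\varepsilon)\kappa}\ll|\omega|\ll N^\vartheta q^{-\varepsilon\kappa}.
\]
Using $N^{1/2}\leq q^\kappa\leq N^d$ and $\varepsilon=8\vartheta$, we obtain $N^{-d+8\vartheta}\ll|\omega|\ll N^{-3\vartheta}$. For $1\leq b\leq X^\vartheta$ and large $X$ it follows that $|b\omega|<1/2$, so that $\|Mb\beta\|=b|\omega|$. Since $D\geq d$, we conclude that
\[
\|b\beta\|\geq|\omega|/M\gg N^{-d+7\vartheta}\gg X^{7\vartheta-K}.
\]
Hence \eqref{eq:minor} holds with $\tau=\vartheta$ for large $X$. Applying Proposition \ref{prop:minor} to each regular class completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:central}, Part II}\label{sec:partII}

It remains to sum over the ranges. We may suppose that $X$ is a large integer. For part (i) put $\ell=0$ and $\vartheta=1/8$. For part (ii) fix $0<\varepsilon<1/4$ and put $\vartheta=\varepsilon/8$. In both cases we apply Proposition~\ref{prop:structure} with $N=g(X+\ell)\asymp X^r$.

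Choose $n_0\geq1$ such that $g$ and its derivatives up to order $r$ are positive on $[n_0,\infty)$. Taylor's formula gives
\[
g(n)-g(n')\geq\gamma(n-n')^r\qquad(n\geq n'\geq n_0).
\]
Each removed interval therefore contains $g(n)$ for only $\mathcal{O}(X^{1-\delta})$ integers $n\geq n_0$. For each of the $\mathcal{O}((\log X)^s)$ remaining intervals $I$, the set
\[
J_I=\{n_0\leq n\leq X+\ell\colon g(n)\in I\}
\]
is an interval of integers. The sets $J_I$ are disjoint and contain all but $\mathcal{O}(X^{1-\delta}(\log X)^s)$ of the positive integers $n\leq X$.

Suppose first that $s\geq2$. Applying Proposition \ref{prop:single} to every $J_I$, we see that both sums in (i) are
\[
\ll X^{1-\delta}(\log X)^s+X^{1-4^{-rD-1}}(\log X)^{s+C}.
\]
Thus (i) holds for every $\eta<\min(\delta,4^{-rD-1})$, and this minimum depends only on $d$, $s$ and $r$.

Suppose next that $r\geq2$. We delete the last $\ell$ elements of each $J_I$, or all of them if there are fewer. This affects $\mathcal{O}((\log X)^s)$ terms, and the shortened intervals satisfy the hypothesis of Proposition \ref{prop:several}. Hence the absolute value of the sum in (ii) is at most
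\[
3\ell^2\varepsilon X+\mathcal{O}\Bigl(X^{1-\delta}(\log X)^s+X^{1-\vartheta4^{-rD}}(\log X)^{s+C}\Bigr).
\]
We divide by $X$, let $X\to\infty$, and then let $\varepsilon\to0$. This gives (ii) and completes the proof of Theorem \ref{thm:central}.\qed

\begin{thebibliography}{99}

\bibitem{BBCP}
D.~H. Bailey, J.~M. Borwein, R.~E. Crandall, and C.~Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 487--518.

\bibitem{BG}
V.~Becher and N.~Graus, \emph{The discrepancy of the Champernowne constant}, arXiv:2407.13114.

\bibitem{BM}
V.~Becher and M.~G. Madritsch, \emph{On a question of Mend\`es France on normal numbers}, arXiv:2108.06804.

\bibitem{BD}
V.~Bergelson and T.~Downarowicz, \emph{On preservation of normality and determinism under arithmetic operations}, arXiv:2506.12929.

\bibitem{Besicovitch}
A.~S. Besicovitch, \emph{The asymptotic distribution of the numerals in the decimal representation of the squares of the natural numbers}, Math. Z. \textbf{39} (1935), 146--156.

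\bibitem{Borel}
E.~Borel, \emph{Les probabilit\'es d\'enombrables et leurs applications arithm\'etiques}, Rend. Circ. Mat. Palermo \textbf{27} (1909), 247--271.

\bibitem{Champernowne}
D.~G. Champernowne, \emph{The construction of decimals normal in the scale of ten}, J. London Math. Soc. \textbf{8} (1933), 254--260.

\bibitem{DE}
H.~Davenport and P.~Erd\H{o}s, \emph{Note on normal decimals}, Canadian J. Math. \textbf{4} (1952), 58--63.

\bibitem{DMR}
M.~Drmota, C.~Mauduit, and J.~Rivat, \emph{Normality along squares}, J. Eur. Math. Soc. \textbf{21} (2019), 507--548.

\bibitem{Harman}
G.~Harman, \emph{Trigonometric sums over primes. I}, Mathematika \textbf{28} (1981), 249--254.

\bibitem{Knight}
M.~J. Knight, \emph{An ``oceans of zeros'' proof that a certain non-Liouville number is transcendental}, Amer. Math. Monthly \textbf{98} (1991), 947--949.

\bibitem{Korobov}
N.~M. Korobov, \emph{On the distribution of digits in periodic fractions}, Mat. Sb. \textbf{89} (1972), 654--670.

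\bibitem{KN}
L.~Kuipers and H.~Niederreiter, \emph{Uniform distribution of sequences}, Wiley, New York, 1974.

\bibitem{Madritsch}
M.~G. Madritsch, \emph{Construction of normal numbers via pseudo-polynomial prime sequences}, arXiv:1412.3285.

\bibitem{Mahler}
K.~Mahler, \emph{Arithmetische Eigenschaften einer Klasse von Dezimalbr\"uchen}, Proc. Kon. Akad. Wetensch. Amsterdam \textbf{40} (1937), 421--428.

\bibitem{ManaiTr}
C.~Manai, \emph{Transcendence meets normality: construction of transcendentally normal numbers}, arXiv:2508.09319.

\bibitem{ManaiMix}
C.~Manai, \emph{Digit mixing under polynomial maps}, arXiv:2606.08325.

\bibitem{ManaiOp}
C.~Manai, \emph{On normality preserving operations}, arXiv:2609.24665.

\bibitem{NS}
Y.~Nakai and I.~Shiokawa, \emph{Discrepancy estimates for a class of normal numbers}, Acta Arith. \textbf{62} (1992), 271--284.

\bibitem{Schiffer}
J.~Schiffer, \emph{Discrepancy of normal numbers}, Acta Arith. \textbf{47} (1986), 175--186.

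\bibitem{Vaughan}
R.~C. Vaughan, \emph{The Hardy--Littlewood method}, second ed., Cambridge Tracts in Mathematics, vol. 125, Cambridge University Press, Cambridge, 1997.

\bibitem{Wall}
D.~D. Wall, \emph{Normal numbers}, Ph.D. thesis, University of California, Berkeley, 1949.

\end{thebibliography}

\end{document}
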